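\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Multi-frequency operators at weak coupling]
{The multi-frequency almost Mathieu operator\\ at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the almost Mathieu operator with two or more frequencies has a
positive Lyapunov exponent at every energy, however small the coupling, for an
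open dense set of frequency vectors. For almost every vector in this set the
whole spectrum is localized. At weak coupling localization was previously known
only for a part of the spectrum. We also show that for a generic frequency
vector no trigonometric polynomial which is genuinely of several variables
has any absolutely continuous spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a real analytic function on $\T^d=\R^d/\Z^d$. The quasi-periodic
Schr\"odinger operator with frequency $\alpha\in\T^d$ and phase
$\theta\in\T^d$ acts on $\ell^2(\Z)$ by
\begin{equation}\label{H}
(H_{\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+V(\theta+n\alpha)u_n .
\end{equation}
Its transfer matrices and its Lyapunov exponent at the energy $E$ are
\begin{equation}\label{L}
\begin{gathered}
A_n(\theta)=\prod_{j=n-1}^{0}
\begin{pmatrix}E-V(\theta+j\alpha)&-1\\1&0\end{pmatrix},\\
L(V,E,\alpha)=\inf_{n\ge1}\frac1n\int_{\T^d}\log\|A_n(\theta)\|\,d\theta .
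\end{gathered}
\end{equation}
We call $\alpha$ non-resonant if $k\cdot\alpha\notin\Z$ for all
$k\in\Z^d\setminus\{0\}$. For such $\alpha$ and every $\theta$, the absolutely
continuous spectrum of \eqref{H} is the essential closure of
\[
Z(V,\alpha)=\{E\in\R: L(V,E,\alpha)=0\},
\]
by the theorems of Ishii--Pastur--Kotani and Last--Simon (see \cite{LS}).

Replace a non-constant $V$ by $\lambda V$. For large $\lambda$ the set $Z$ is
empty \cite{Her}, \cite{BG}, \cite{Bou2}. For Diophantine $\alpha$ and
$|\lambda|<\lambda_0(V,\alpha)$, on the other hand, the spectrum is purely
absolutely continuous \cite{Eli}. If $d=1$ then some absolutely continuous
spectrum is present for every irrational $\alpha$, below a threshold which does
not depend on $\alpha$ \cite{AFK}.

Much less is understood about a fixed weak potential when $d\geq2$, which we
assume from now on. The basic example is the almost Mathieu potential
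\begin{equation}\label{AMO}
V(\theta)=2\lambda\cos2\pi\theta_1+\cdots+2\lambda\cos2\pi\theta_d .
\end{equation}
For $d=2$ and any $\lambda\neq0$, Bourgain \cite{Bou1} found a set of $\alpha$
of positive measure for which this operator has \emph{some} point spectrum.
Avila and Jitomirskaya, in work reported in \cite{HWZ}, constructed an extremely
Liouville $\alpha\in\T^2$ for which a \emph{typical} analytic potential has no
absolutely continuous spectrum. In the opposite direction, Hou, Wang and Zhou
\cite{HWZ} showed that such spectrum survives at weak coupling for many other
Liouville frequencies. (For the skew shift, which is expected to behave more
randomly, see \cite{Skew}.) These results do not decide whether a given weak
potential such as \eqref{AMO} can lose all of its absolutely continuous
spectrum, still less whether it can have a positive exponent and be localized at
all energies. We show that both happen, and that in the topological sense they
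are the rule.

The first theorem applies to all trigonometric polynomials. We say that such a
$V$ has rank at least two if it is not a function of a single linear form
$k\cdot\theta$.

\begin{theorem}\label{thm1}
There is a residual set of $\alpha\in\T^d$ with the following property. For
every real trigonometric polynomial $V$ of rank at least two, $Z(V,\alpha)$ has
Hausdorff dimension zero, and $H_{\alpha,\theta}$ has no absolutely continuous
spectrum for any $\theta$.
\end{theorem}

By \cite{AFK} the condition on the rank cannot be dropped. Theorem~\ref{thm1}
leaves exceptional energies, and it says nothing about Diophantine frequencies.
Our main result removes both defects for the potentials
\begin{equation}\label{V}
V(\theta)=2\lambda_1\cos(2\pi D_1\theta_1)+2\lambda_2\cos(2\pi D_2\theta_2)
+U(\theta),\qquad \lambda_1\lambda_2\ne0 .
\end{equation}
Here $D_1,D_2$ are coprime positive integers, and $U$ is any real trigonometric
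polynomial on $\T^d$ whose modes $k$ satisfy
\begin{equation}\label{norm}
\|k\|:=\frac{|k_1|}{D_1}+\frac{|k_2|}{D_2}<1 .
\end{equation}
There is no condition of size or of genericity on the coefficients, and
\eqref{AMO} is included for every $d\ge2$ and every $\lambda\neq0$. Let
$\Omega(V)$ be the open set of those $\alpha$ which have a neighbourhood on
which $L(V,E,\cdot)$ is bounded below by a positive constant independent of
$E\in\R$.

\begin{theorem}\label{thm2}
For every $V$ of the form \eqref{V}, the open set $\Omega(V)$ is dense in
$\T^d$. Moreover the intersection of the sets $\Omega(V)$ over all such $V$ is
residual.
\end{theorem}

Thus for a generic $\alpha$ the potential \eqref{AMO} has a positive exponent at
all energies and all non-zero couplings. By \cite{Eli} the measure of
$\Omega(\lambda V)$ tends to zero with $\lambda$, so density cannot be improved
to full measure. The shape \eqref{V} enters through a monodromy computation, and
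we do not know whether Theorem~\ref{thm2} holds for all the potentials of
Theorem~\ref{thm1}.

Since $\Omega(V)$ is open, almost all of its points are Diophantine. This has
consequences for \eqref{H} and for its Aubry dual on $\ell^2(\Z^d)$,
\begin{equation}\label{dual}
(\widehat H_{\alpha,x}\psi)(k)=\sum_{l}\widehat V(l)\psi(k-l)
+2\cos 2\pi(x+k\cdot\alpha)\,\psi(k).
\end{equation}

\begin{theorem}\label{thm3}
Let $V$ be of the form \eqref{V}.

\emph{(i)} For every $\theta$ and almost every $\alpha\in\Omega(V)$, the
operator $H_{\alpha,\theta}$ has pure point spectrum with exponentially decaying
eigenfunctions.

\emph{(ii)} For every non-resonant $\alpha\in\Omega(V)$ and every $x\in\T$, the
operator $\widehat H_{\alpha,x}$ has no eigenvalues.
\end{theorem}

For \eqref{AMO}, the operator $\lambda^{-1}\widehat H_{\alpha,x}$ is the
Laplacian on $\Z^d$ plus a cosine potential of arbitrarily large amplitude
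$2/\lambda$. Here \cite{Bou1} produced some continuous spectrum, and (ii) shows
that the entire spectrum can be continuous.

The proofs all take place near a rational $\alpha$, and are arranged as follows.
When $\alpha$ is moved slightly in a rational direction, the transfer matrix
becomes a long product of slowly varying matrices. Its growth and its rotation
are then described by integrals over closed lines in $\T^d$. This is the setting
of the adiabatic theory of Fedotov and Klopp \cite{FK}, and slow variation also
underlies \cite{Bou1} and \cite{Avi}. In \S2 we combine it with a semicontinuity
argument like that of Avila and Damanik \cite{AD} to prove Theorem~\ref{thm1}.
Theorem~\ref{thm2} takes up \S\S3--6. To reach every energy one has to know that
the rotation integrals are never constant when the line is displaced. In \S3 we
write their derivatives as periods on a family of hyperelliptic curves, and
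choose the direction so that the branch points form two clusters governed by two
primes. In \S4 we use the monodromy at infinity to show that no period vanishes
identically. The passage to complex infinity goes back to Thomas \cite{Tho}, and
the monodromy of Fermi curves was studied in \cite{GKT}. In \S5 we deduce that
the exponent becomes positive at all energies at nearby rational frequencies,
and that almost none of it is lost when the step is repeated. Iterating, we reach
a non-resonant frequency in \S6. Theorem~\ref{thm3} is derived in \S7, and three
elementary lemmas are proved in the Appendix.

We write $e(x)=e^{2\pi ix}$, and regard trigonometric polynomials also as Laurent
polynomials in $e(\theta_1),\dots,e(\theta_d)$. A convergent sequence or a compact
set of potentials always lies in a fixed finite-dimensional space.

\section{Theorem~\ref{thm1}}

\subsection{Rational frequencies}
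The matrices
$\left(\begin{smallmatrix}c&-1\\1&0\end{smallmatrix}\right)$, $c\in\R$, act on the
argument $\varphi\in\R$ of a plane vector by lifts which depend continuously on
$c$, with $c=0$ acting by $\varphi\mapsto\varphi+\pi/2$. Hence every product $A$
of such matrices has a lift $\widetilde A$, with a translation number $\rot A$.
This number is continuous in the factors, and
\begin{equation}\label{rot}
|\widetilde A(\varphi)-\varphi-\rot A|\le\pi \qquad(\varphi\in\R).
\end{equation}
It lies in $\pi\Z$ exactly when $|\tr A|\ge2$, and otherwise
$\tr A=2\cos(\rot A)$. We denote the spectral radius by $\rad A$.

If $\alpha$ has finite order $q$ in $\T^d$, put
\[
B=A_q,\qquad \Delta=\tr B,\qquad \ell=\log\rad B,\qquad \rho=\rot B .
\]
These are functions of $\theta$, and $\Delta$ is called the discriminant. We have
\begin{equation}\label{Lrat}
L(V,E,\alpha)=\frac1q\int_{\T^d}\ell(\theta)\,d\theta .
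\end{equation}
So at a rational $\alpha$ the exponent is continuous in $(V,E)$, and it vanishes
if and only if $|\Delta|\le2$ on $\T^d$.

\begin{lemma}\label{oneband}
Suppose that $\alpha$ is rational, $L(V,E,\alpha)=0$, and the Laurent polynomial
$\Delta^2-4$ is square-free. Then there is an integer $j$ such that
$(j-1)\pi<\rho(\theta)<j\pi$ for a dense set of $\theta$.
\end{lemma}

\begin{proof}
Since $4-\Delta^2\geq0$ on $\R^d$, its real zeros are singular points of the
reduced hypersurface $\Delta^2=4$. They therefore form a real analytic set of
codimension at least two. The complement of this set is dense and connected, and
on it $\rho$ avoids $\pi\Z$.
\end{proof}

Given $p\in\Z^d$, we approach $\alpha$ through the frequencies
\begin{equation}\label{an}
\alpha_n=\alpha+\frac{p}{qn}.
\end{equation}
Let $(V_n,E_n)\to(V,E)$, where $n$ may be restricted to a subsequence. Write
$B_n$ and $M_n$ for the matrices $A_q$ and $A_{qn}$ formed with
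$(V_n,E_n,\alpha_n)$. Then $B_n\to B$ locally uniformly on $\C^d$. Since
$q\alpha_n=p/n$ in $\T^d$,
\begin{equation}\label{Mn}
\begin{gathered}
M_n(\theta)=\prod_{j=n-1}^{0}B_n\Big(\theta+\frac jn p\Big),\\
L(V_n,E_n,\alpha_n)=\frac1{qn}\int_{\T^d}\log\rad M_n(\theta)\,d\theta .
\end{gathered}
\end{equation}
For an interval $J$ we put
\begin{equation}\label{S}
S_J(\theta)=\int_J\rho(\theta+tp)\,dt,\qquad S=S_{[0,1]} .
\end{equation}

\begin{lemma}\label{const}
Suppose that for each $n$ the order of $\alpha_n$ is $n$ or $qn$, and that
$(V_n,E_n,\alpha_n)$ satisfies the hypotheses of Lemma~\ref{oneband}. Then $S$ is
constant.
\end{lemma}

\begin{proof}
The matrix $M_n$ is the first or the $q$-th power of the transfer matrix over
one period of $\alpha_n$. By Lemma~\ref{oneband} the oscillation of
$\rot M_n$ on $\T^d$ is at most $q\pi$. On the other hand $n^{-1}\rot M_n\to S$
pointwise, by \eqref{rot} and Lemma~\ref{slow}(ii).
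\end{proof}

\subsection{Two lemmas on the periodic problem}
Let $\cK$ be a compact set of real trigonometric polynomials of rank at least
two, all having the same set $F$ of modes. Countably many such sets contain all
the potentials of Theorem~\ref{thm1}. Fix two linearly independent vertices
$\mathbf k,\mathbf k'$ of the symmetric polytope $\operatorname{conv}F$.

\begin{lemma}\label{sqfree1}
Let $V\in\cK$, and suppose that $\alpha$ and $\mathbf k'\cdot\alpha$ have the
same order $q$. Then $\Delta^2-4$ is square-free for all but finitely many $E$.
\end{lemma}

\begin{proof}
As a polynomial in $E$, $\Delta\mp2$ is the characteristic polynomial of the
$q\times q$ periodic or antiperiodic Jacobi matrix with diagonal
$V(\theta+j\alpha)$. Let $\theta$ go to infinity in an imaginary direction in
which $e(\mathbf k'\cdot\theta)$ dominates the other modes. After division by
$\widehat V(\mathbf k')e(\mathbf k'\cdot\theta)$ the matrix tends to the diagonal
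matrix with the distinct entries $e(j\mathbf k'\cdot\alpha)$. Hence $\Delta\mp2$,
which is monic in $E$, has no repeated factor as a polynomial in $E$ and the
$e(\pm\theta_j)$ jointly. In characteristic zero the same then holds for all but
finitely many specializations of $E$. Finally $\Delta-2$ and $\Delta+2$ are
coprime.
\end{proof}

Now take $\alpha$ of prime order $q$ with $\mathbf k'\cdot\alpha\notin\Z$. Such
$\alpha$ are dense. Choose $p\in q\Z^d$ with
\begin{equation}\label{pk}
\mathbf k\cdot p=0,\qquad \mathbf k'\cdot p\ne0 .
\end{equation}
If $n$ is a large prime, then $\alpha_n$ and $\mathbf k'\cdot\alpha_n$ both have
order $qn$.

\begin{lemma}\label{countable}
For $V\in\cK$ there are at most countably many $E\in Z(V,\alpha)$ for which
$S(\theta)=S(E,\theta)$ is independent of $\theta$.
\end{lemma}

\begin{proof}
For $1\le j\le q$, the energies with $(j-1)\pi<\rho(\theta)<j\pi$ form the
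interior of a band of $H_{\alpha,\theta}$, whose ends are continuous in $\theta$.
Let $I_j$ be the interior of the intersection of these bands over all $\theta$.
By Lemmas~\ref{oneband} and~\ref{sqfree1}, the intervals $I_j$ contain all but
finitely many points of $Z(V,\alpha)$. On $I_j$ we have $|\Delta|<2$ for all
$\theta$, so $S$ is analytic in $E$. If the lemma fails, there is therefore a
non-empty $I_j$ on which $S(E,\theta)=S(E,0)$ for all $\theta$.

Let $\cN_\theta$ be the average over $t\in[0,1]$ of the density of states of the
periodic operator $H_{\alpha,\theta+tp}$. By the Thouless formula, the function
$\int\log(E-E')\,d\cN_\theta(E')$, holomorphic in the upper half plane, extends
continuously to $I_j$ with values $iS(E,\theta)/q$. By the reflection principle
it does not depend on $\theta$, and so neither does $\cN_\theta$.

Consider the $q$-th moment of $\cN_\theta$. It is the average of
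$V(\theta+j\alpha+tp)^q$ over $j$ and $t$, plus averages of products of fewer
than $q$ values of $V$. Since $\mathbf k$ is a vertex, $q\alpha=0$ and
$\mathbf k\cdot p=0$, the coefficient of $e(q\mathbf k\cdot\theta)$ in this
moment is $\widehat V(\mathbf k)^q\neq0$. This is a contradiction.
\end{proof}

\subsection{Completion of the proof}
Fix $0<s<1$, and call a positive measure $\mu$ on $\R$ admissible if
$\mu(I)\le|I|^s$ for every interval $I$. Let $\Phi_s(V,\alpha)$ be the supremum of
the masses of the admissible measures carried by $Z(V,\alpha)$. For $V\in\cK$
these all live on one compact interval.

The Thouless formula $L(V,E,\alpha)=\int\log|E-E'|\,d\cN(E')$ holds for every $E$
\cite{CS}. Here $\cN$ is the density of states averaged over $\theta$, which is
weakly continuous in $(V,\alpha)$ because its moments are. If admissible measures
$\mu_n$ on a compact interval converge weakly to $\mu$, then $\mu$ is admissible
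and the logarithmic potentials converge locally uniformly. By Fubini's theorem,
\begin{equation}\label{weak}
\int L(V_n,E,\beta_n)\,d\mu_n(E)\longrightarrow\int L(V,E,\beta)\,d\mu(E)
\end{equation}
whenever $(V_n,\beta_n)\to(V,\beta)$. Hence $\Phi_s$ is upper semicontinuous, and
for $\delta>0$ the set
\[
G=\{\beta\in\T^d:\Phi_s(V,\beta)<\delta\text{ for all }V\in\cK\}
\]
is open.

We claim that $\alpha_n\in G$ for all large primes $n$, with $\alpha$ and $p$ as
in \eqref{pk}. If not, then along a subsequence there are $V_n\to V$ in $\cK$, and
admissible measures $\mu_n$ on the closed sets $Z(V_n,\alpha_n)$ which converge to
some $\mu\ne0$. By \eqref{weak} the support of $\mu$ lies in $Z(V,\alpha)$, and it
is uncountable. Any $E$ in it is a limit of points $E_n$ in the support of
$\mu_n$. As $\mu_n$ has no atoms, $E_n$ can be chosen outside the finite set which
Lemma~\ref{sqfree1} excludes for $(V_n,\alpha_n)$. Then Lemma~\ref{const} shows
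that $S(E,\cdot)$ is constant. This contradicts Lemma~\ref{countable}.

So $G$ is open and dense. Intersect the sets $G$ over the countably many $\cK$
and over rational $s$ and $\delta$, and discard the resonant frequencies. On the
resulting residual set $\Phi_s$ vanishes for all $V$ and $s$, so
$\dim Z(V,\alpha)=0$ by Frostman's lemma. The absence of absolutely continuous
spectrum follows, and Theorem~\ref{thm1} is proved. \qed

\section{Theorem~\ref{thm2}: the choice of a direction}

\subsection{The discriminant}
In \S\S3--6 we fix $D_1,D_2$ and a compact set $\cK$ of potentials \eqref{V} on
which
\begin{equation}\label{order}
|\lambda_1|\le|\lambda_2| .
\end{equation}
Up to an exchange of the first two coordinates, countably many such sets contain
all the potentials \eqref{V}. It is therefore enough to show that
$\bigcap_{V\in\cK}\Omega(V)$ contains a dense open set.

Call $\alpha$ \emph{good} if its order is an odd prime $q\nmid D_1D_2$ and neither
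of $D_2\alpha_2\pm D_1\alpha_1$ is an integer. The good frequencies are dense.

\begin{lemma}\label{shape}
Let $\alpha$ be good. Then
\[
\Delta(\theta)=-2\lambda_1^q\cos(2\pi qD_1\theta_1)
-2\lambda_2^q\cos(2\pi qD_2\theta_2)+\sum_{k\in F}c_k\,e(k\cdot\theta),
\]
where $F$ is a finite set independent of $V\in\cK$ and of $E$, and every $k\in F$
satisfies $\|k\|<q$ and $k\cdot\alpha\in\Z$.
\end{lemma}

\begin{proof}
The trace is invariant under $\theta\mapsto\theta+\alpha$, so its modes satisfy
$k\cdot\alpha\in\Z$. It equals $\prod_j(E-V(\theta+j\alpha))$ plus signed products
of fewer factors. By \eqref{norm} all its modes have $\|k\|\le q$, and those with
$\|k\|=q$ are read off from the four products
\[
\prod_{j=0}^{q-1}\big\{-\lambda_1e(\pm D_1(\theta_1+j\alpha_1))
-\lambda_2e(\pm D_2(\theta_2+j\alpha_2))\big\}.
\]
As $j$ varies, the ratio of the two terms is multiplied by each $q$-th root of
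unity once. Since $q$ is odd, the product equals
$-\lambda_1^qe(\pm qD_1\theta_1)-\lambda_2^qe(\pm qD_2\theta_2)$.
\end{proof}

\subsection{Two primes}
\begin{lemma}\label{primes}
Let $\alpha$ be good and $K\geq1$. There is $p\in\Z^d$ with $p/q=\alpha$ in
$\T^d$ such that
\[
r_\pm=D_2p_2\pm D_1p_1
\]
are both prime, and each term of the sequence $1,p_3,\dots,p_d,p_1,p_2$ after the
first is at least $K$ times the one before.
\end{lemma}

\begin{proof}
Choose $p_3,\dots,p_d$ first. Next choose $p_1^0,p_2^0$ in the required classes
modulo $q$, so that each prime factor of $2D_1D_2$ divides exactly one of
$D_1p_1^0$ and $D_2p_2^0$. This is possible because $D_1$ and $D_2$ are coprime.
The numbers $r^0_\pm=D_2p_2^0\pm D_1p_1^0$ are then prime to $2qD_1D_2$. For fixed
$\varepsilon>0$ and large $X$, the prime number theorem in progressions gives
primes $r_\pm\equiv r_\pm^0\pmod{2qD_1D_2}$ with
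\[
X\le r_-\le(1+\varepsilon)X,\qquad
(1+2\varepsilon)X\le r_+\le(1+3\varepsilon)X .
\]
Put $p_1=(r_+-r_-)/(2D_1)$ and $p_2=(r_++r_-)/(2D_2)$. These are integers in the
required classes. They have the required sizes if $\varepsilon$ is small and then
$X$ is large.
\end{proof}

If $K$ is large, then $k\cdot p\ne0$ for all non-zero $k$ in any prescribed finite
subset of $\Z^d$. Let $\mathbf e_1,\mathbf e_2$ be the first two coordinate
vectors, and write
\[
\theta=\theta'+\sigma\mathbf e_1+t\,p/q,\qquad
\theta'=(0,0,\theta'_3,\dots,\theta'_d).
\]
Fix a real $\theta'$, and put $x=e(\sigma)$, $w=e(t)$, $m=qD_1$, $a=D_1p_1$ and
$b=D_2p_2$. By Lemma~\ref{shape} the discriminant becomes
\begin{equation}\label{f}
f(x,w)=\Lambda_1(x^mw^a+x^{-m}w^{-a})+\Lambda_2(w^b+w^{-b})
+\sum c_{ij}x^iw^j ,
\end{equation}
with $\Lambda_1=-\lambda_1^q$, $\Lambda_2=-\lambda_2^q$, and
$(i,j)=(k_1,k\cdot p/q)\in\Z^2$ for $k\in F$. If $K$ is large in terms of $\alpha$
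and $\cK$, the following hold.
\begin{itemize}
\item[(A)] $0<a<b/3$, and $r_\pm=b\pm a$ are primes greater than $2m$.
\item[(B)] Each $(i,j)$ in the sum lies in the interior of the parallelogram with
vertices $\pm(m,a)$, $\pm(0,b)$, and $j\ne a$, $j\neq 2a-b$.
\item[(C)] $\Lambda_1,\Lambda_2$ are real and $0<|\Lambda_1|\le|\Lambda_2|$.
\end{itemize}
Indeed (A) is clear and (C) is \eqref{order}. The coordinates of $(i,j)$ in the
basis $(m,a),(0,b)$ are $k_1/(qD_1)$ and $k_2/(qD_2)+O(1/K)$, which gives the
first part of (B). The two excluded values of $j$ would make $p$ orthogonal to
$k-qD_1\mathbf e_1$ or to $k-2qD_1\mathbf e_1+qD_2\mathbf e_2$, and these vectors
are non-zero because $\|k\|<q$.

We say that such a $p$ is \emph{adapted} to $\alpha$. It is important that one
$p$ serves for all $E$, all $V\in\cK$ and all $\theta'$.

\section{The periods of a family of hyperelliptic curves}

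\subsection{The result}
Let $f$ be any Laurent polynomial \eqref{f} satisfying (A), (B) and (C). Call
$x\in\C^*$ regular if $f(x,\cdot)^2-4$ has $4b$ distinct roots. For regular $x$
let $C_x$ be the compact Riemann surface of
\[
y+y^{-1}=f(x,w).
\]
It is a double cover of the $w$-sphere, of genus $2b-1$. The forms
$w^{j-1}dw/(y-y^{-1})$ with $|j|<b$ are holomorphic on it, and hence so is
\[
\omega_x=\frac{x\,\partial_xf(x,w)}{y-y^{-1}}\,\frac{dw}{w}.
\]

\begin{proposition}\label{period}
All but finitely many $x$ are regular. Let $x_0$ be regular and let $\gamma$ be a
non-zero class in $H_1(C_{x_0},\Q)$, transported to the nearby curves. Then
$\int_\gamma\omega_x$ does not vanish identically near $x_0$.
\end{proposition}

\subsection{The roots for large $x$}
Let $\beta=\pm b$ and $r=|\beta-a|$, so that $r$ is one of the primes $r_\mp$. Let
$w_0$ be one of the $r$ roots of $\Lambda_1x^mw^a+\Lambda_2w^\beta=0$ in $\C^*$,
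and put $Y=\Lambda_2w_0^\beta$. Up to non-zero constants, $w_0$ is
$x^{m/(\beta-a)}$ and $Y$ is $x^h$, where $h=mb/r$. With $w=w_0e^\tau$ the
equation $f=c$ reads
\begin{equation}\label{tau}
e^{\beta\tau}-e^{a\tau}
+\frac{\Lambda_2^2e^{-\beta\tau}-\Lambda_1^2e^{-a\tau}}{Y^2}
+\sum c_{ij}\frac{x^iw_0^j}{Y}e^{j\tau}=\frac cY .
\end{equation}
Here $x^iw_0^j/Y$ is a non-zero constant times $x^{-\nu_{ij}}$, where
\[
\nu_{ij}=h-i-\frac{jm}{\beta-a}=-i+\frac{(\beta-j)m}{\beta-a}.
\]
This affine function of $(i,j)$ is $0$ on the side of the parallelogram joining
$(m,a)$ to $(0,\beta)$, and is $2h$ on the opposite side. So $0<\nu_{ij}<2h$. That
side is a primitive vector, so the $\nu_{ij}$ are distinct. An integral $\nu_{ij}$
would require $j\equiv a\pmod r$. Since $|j|<b$ and $a<b/3$, this leaves only
$j=a$ and $j=2a-b$, which (B) excludes. The number $2h$ is not an integer either,
since the prime $r$ divides neither $2m$ nor $b$.

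By the implicit function theorem, for large $x$ and $|c|\le4$ the equation
\eqref{tau} has a unique small solution $\tau(x,c)$. It is a convergent power
series in $c/Y$, $Y^{-2}$ and the $c_{ij}x^iw_0^j/Y$. In this way we obtain
$r_-+r_+=2b$ distinct roots $w_\iota(x,c)$ of $f=c$, and so all of them. They form
an outer cluster ($\beta=b$) and an inner cluster ($\beta=-b$). In particular all
large $x$ are regular. As the irregular $x$ are the zeros of a Laurent polynomial,
the first assertion of the proposition follows.

Put
\[
\bar\tau(x)=\frac1{2\pi}\int_0^{2\pi}\tau(x,2\cos\varphi)\,d\varphi .
\]
This is a convergent series in $x^{-1/r}$, and we claim that its leading term is
\begin{equation}\label{frac}
\kappa x^{-\nu},\qquad\text{with }\kappa\ne0\text{ and }\nu\notin\Z .
\end{equation}
The odd powers of $c$ average to zero. If some $c_{ij}$ is non-zero, the leading
term therefore comes from the non-zero $c_{ij}$ with the least $\nu_{ij}$. If all
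of them vanish, we solve \eqref{tau} to second order. Since $c^2$ has mean $2$,
\[
\bar\tau=-\frac1{(\beta-a)Y^2}
\Big(\frac{\beta+a}{\beta-a}+\Lambda_2^2-\Lambda_1^2\Big)+O(Y^{-4}).
\]
The bracket is positive by (A) and (C), so \eqref{frac} holds with $\nu=2h$.

\subsection{The monodromy at infinity}
\begin{proof}[Proof of Proposition~\ref{period}]
Suppose that the period vanishes, and continue it along a path of regular values
to a large $x$. Let $\cH\subset H_1(C_x,\Q)$ be the space of classes whose period
vanishes identically near $x$. It is non-zero, and it is invariant under the
monodromy $\mathsf M$ around a large circle.

The $2b$ short arcs $I_\iota=w_\iota(x,[-2,2])$ are disjoint. Above $I_\iota$ lies
a closed curve $\delta_\iota$, parametrized by $y=e^{i\varphi}$. These curves cut
$C_x$ into the two planar pieces $|y|>1$ and $|y|<1$. Hence they span a Lagrangian
subspace $\cA$ of $H_1(C_x,\Q)$, and the only relation among them is
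$\sum\delta_\iota=0$.

We first show that $\cH\cap\cA\neq0$. Let $x$ run $r_+r_-$ times around the
circle. By \eqref{tau},
\[
\frac{w_\iota(x,c)}{w_\iota(x,0)}=1+\frac{(1+o(1))\,c}{(\beta-a)Y}.
\]
Up to errors which do not affect the isotopy class, the outer cluster thus turns
rigidly through $mr_+$ revolutions and the inner cluster through $-mr_-$. Relative
to its cluster, each arc spins through $-hr_+r_-$ revolutions. A full rotation of
the sphere is trivial as a mapping class. So the resulting mapping class of the
sphere, marked at the branch points, is a product of twists about disjoint
circles: one separating the clusters, and one around each arc. In every case the
inside turns clockwise, relative to the outside, a positive whole number of times.

These circles avoid the arcs. Each of them therefore lifts to two closed curves
with classes in $\cA$, and for the circle around $I_\iota$ the classes are
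$\pm\delta_\iota$. Since $\mathsf M^{r_+r_-}$ fixes every $\delta_\iota$, it is the
product of the corresponding Dehn twists in the lifted curves, and not the
composite of that product with the hyperelliptic involution. By the
Picard--Lefschetz formula (see \cite[Chapter 6]{FM}),
\[
\mathsf M^{r_+r_-}\gamma-\gamma
=\pm\sum_{\delta} n_\delta\,(\gamma\cdot\delta)\,\delta ,\qquad n_\delta>0,
\]
where $\delta$ runs over the lifted curves. Take $0\ne\gamma\in\cH$. The class
above lies in $\cH\cap\cA$, and its intersection number with $\gamma$ is
$\pm\sum n_\delta(\gamma\cdot\delta)^2$. So either this class is non-zero, or
$\gamma$ is orthogonal to $\cA$ and therefore belongs to $\cA$. In both cases
$\cH\cap\cA\ne0$.

Now $\mathsf M$ permutes the $\delta_\iota$ in two cycles, of lengths $r_+$ and
$r_-$. Thus $\cA=\cA_0\oplus\cA_+\oplus\cA_-$, where $\cA_0$ is spanned by the sum
over the outer cluster, and $\cA_\pm$ by the differences within the cluster of
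size $r_\pm$. The characteristic polynomials of $\mathsf M$ on these spaces are the
cyclotomic polynomials of orders $1,r_+,r_-$, which are distinct and irreducible
over $\Q$. It follows that $\cH$ contains one of the three spaces.

On $\delta_\iota$ we have $\partial_wf\,dw=(y-y^{-1})\,dy/y$, and so
$\omega_x=-x\,\partial_x\log w_\iota\cdot dy/y$. Hence
\[
\int_{\delta_\iota}\omega_x=-2\pi i\Big(\frac m{\beta-a}+x\bar\tau'(x)\Big).
\]
The sum of these periods over the outer cluster tends to $-2\pi im$, which rules
out $\cA_0$. If $\cH$ contained $\cA_+$ or $\cA_-$, then the $r$ branches of the
corresponding function $x\bar\tau'(x)$ would coincide. Its expansion would then
contain only integral powers of $x$, contrary to \eqref{frac}.
\end{proof}

\subsection{Consequences for the discriminant}
Let $\alpha$ be good and $p$ adapted to it, and let $V\in\cK$ and $E\in\R$ be
arbitrary. Call $\theta\in\R^d$ regular if all the zeros $t\in\C$ of
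$\Delta(\theta+tp)^2-4$ are simple. By Proposition~\ref{period}, on every line
parallel to $\mathbf e_1$ the irregular points form a discrete set.

\begin{lemma}\label{sqfree2}
The Laurent polynomial $\Delta^2-4$ is square-free.
\end{lemma}

\begin{proof}
A repeated factor has no zeros on $\theta+\C p$ when $\theta$ is regular. So it is
a monomial times a Laurent polynomial which is constant in the direction $p$. The
latter divides the leading coefficient of $\Delta(\theta+tp)^2-4$ as a polynomial
in $e(t)$, and by \eqref{f} this coefficient is a monomial.
\end{proof}

\begin{lemma}\label{nonconst}
Let $\theta$ be regular, and let $J$ be an interval of one of the following kinds.

\emph{(i)} $J=[0,1]$, and $|\Delta(\theta+tp)|<2$ on $J$.

\emph{(ii)} $|\Delta(\theta+tp)|>2$ at the ends of $J$, and
$|\Delta(\theta+tp)|\leq2$ on exactly one subinterval.

\noindent
Then $\sigma\mapsto S_J(\theta+\sigma\mathbf e_1)$ is not constant on any
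neighbourhood of $0$.
\end{lemma}

\begin{proof}
The function $\rho$ is continuous, it is locally constant where $|\Delta|>2$, and
$\Delta=2\cos\rho$ elsewhere. For small real $\sigma$ this gives
\[
\frac{d}{d\sigma}S_J(\theta+\sigma\mathbf e_1)
=\pm\int_{\{t\in J:\,|\Delta|<2\}}\frac{\partial_\sigma\Delta}{\sqrt{4-\Delta^2}}\,dt .
\]
The right-hand side is a non-zero constant multiple of $\int_\gamma\omega_x$. In
case (i) $\gamma$ is a lift of the circle $|w|=1$, and in case (ii) it is the
closed curve above an arc of this circle joining two branch points. The class of
$\gamma$ is non-zero, because the period of the holomorphic form
$dw/(w(y-y^{-1}))$ over it is a non-zero multiple of $\int dt/\sqrt{4-\Delta^2}$.
Periods are holomorphic in $x$, so Proposition~\ref{period} applies.
\end{proof}

\section{Theorem~\ref{thm2} with $\alpha$ rational}

In this section $\alpha$ is good, $p$ is adapted to it, and $\alpha_n$ is given by
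\eqref{an}.

\subsection{The exponent does not drop}
\begin{proposition}\label{lsc}
If $(V_n,E_n)\to(V,E)$ in $\cK\times\R$, then
\[
\liminf_{n\to\infty}L(V_n,E_n,\alpha_n)\ge L(V,E,\alpha).
\]
\end{proposition}

This is false for $V=2\lambda\cos2\pi\theta_2$ with $0<|\lambda|<1$, where at
suitable energies the expansions gained on successive hyperbolic stretches cancel.
Lemma~\ref{nonconst} is what prevents this.

\begin{proof}
Put
\[
u_n(\theta)=\frac1n\log\rad M_n(\theta),\qquad
u(\theta)=\int_0^1\ell(\theta+tp)\,dt .
\]
The $u_n$ are non-negative and uniformly bounded. We shall show that for every
regular $\theta$
\begin{equation}\label{local}
\liminf_{\delta\to0}\ \liminf_{n\to\infty}\
\frac1{2\delta}\int_{-\delta}^{\delta}u_n(\theta+\sigma\mathbf e_1)\,d\sigma
\ge u(\theta).
\end{equation}
Granting this, Lebesgue's differentiation theorem shows that on each circle
parallel to $\mathbf e_1$, every weak-$*$ limit point of the $u_n$ is at least $u$
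almost everywhere. Fatou's lemma then gives $\liminf\int u_n\ge\int u$ on $\T^d$.
By \eqref{Lrat} and \eqref{Mn} this is the proposition.

Fix a regular $\theta$. If $|\Delta(\theta+tp)|\le2$ for all $t$, then
$u(\theta)=0$ and there is nothing to prove. If $|\Delta(\theta+tp)|>2$ for all
$t$, then Lemma~\ref{barrier} gives
$\tr M_n=\pm(\kappa(1+\xi\xi')+\kappa^{-1})$, and \eqref{local} follows.

In the remaining case the set $\{t:|\Delta(\theta+tp)|>2\}$ consists of $s\ge1$
open arcs of $\R/\Z$, with disjoint closures. Let $T_1,\dots,T_s>0$ be the
integrals of $\ell(\theta+tp)$ over them, so that $\sum T_i=u(\theta)$. Take
$\eta>0$ so small that
\begin{equation}\label{eta}
s(\eta+\sqrt\eta)<2\min_i\,(T_i-2\eta).
\end{equation}
Choose a closed interval $J_i$ inside the $i$-th arc, so large that $\ell<\eta$ on
the closed intervals $J_i'$ which join $J_i$ to $J_{i+1}$. (Indices are taken
modulo $s$.) Then $\int_{J_i}\ell\ge T_i-\eta$.

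Let $\delta$ be sufficiently small and then $n$ large, and consider the phases
$\theta+\sigma\mathbf e_1$ with $\sigma\in\C$, $|\sigma|<4\delta$. Let $\Pi_n(J)$
be the part of the product \eqref{Mn} with $j/n\in J$, as in the Appendix. By
Lemma~\ref{barrier},
\[
\Pi_n(J_i)=R_i'\left\{\kappa_i\binom1{\xi_i}(1,\ \xi_i')
+\kappa_i^{-1}\diag(0,1)\right\}R_i^{-1},
\qquad|\kappa_i|\ge e^{(T_i-2\eta)n}.
\]
Define
\[
W_i=R_{i+1}^{-1}\,\Pi_n(J_i')\,R_i',\qquad
g_i=(1,\ \xi_{i+1}')\,W_i\binom1{\xi_i}.
\]
By Lemma~\ref{slow}(i) we have $\|W_i\|\le\frac12e^{\eta n}$. So $g_i$ is
holomorphic in $\sigma$ with $|g_i|\le e^{\eta n}$, and
\begin{equation}\label{trace}
\tr M_n=\kappa_1\cdots\kappa_s
\Big\{g_1\cdots g_s+O\big(e^{s\eta n}\max_i|\kappa_i|^{-2}\big)\Big\}.
\end{equation}

It remains to bound the $g_i$ from below. For real $\sigma$ all the quantities
above are real. The matrices $R_i,R_i'$ do not depend on $\sigma$, and the vectors
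$(1,\xi_i)$ and $(1,\xi'_{i+1})$ stay in the right half plane. By
Lemma~\ref{slow}(ii), the vector $W_i\binom1{\xi_i}$ has an argument, continuous
in $\sigma$, which equals $nS_{J_i'}(\theta+\sigma\mathbf e_1)+o(n)$ at each fixed
$\sigma$. By Lemma~\ref{nonconst}(ii), the oscillation of this argument on
$[-\delta,\delta]$ tends to infinity with $n$. So for large $n$ there is a point
$\sigma_0\in[-\delta,\delta]$ at which the vector is parallel to
$(1,\xi_{i+1}')$. There
\[
|g_i(\sigma_0)|\ge\|W_i\|^{-1}\ge e^{-\eta n}.
\]
By Lemma~\ref{harnack}, the non-negative function $\log(e^{\eta n}/|g_i|)$ has
mean at most $2C_0\eta n$ on $[-\delta,\delta]$. Hence, outside a proportion
$2sC_0\sqrt\eta$ of this interval, $|g_i|\ge e^{-\sqrt\eta\,n}$ for every $i$. At
such points the first term in \eqref{trace} dominates, by \eqref{eta}, and
\[
u_n(\theta+\sigma\mathbf e_1)\ge u(\theta)-2s\eta-s\sqrt\eta-o(1).
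\]
Elsewhere $u_n\ge0$. Since $\eta$ is arbitrarily small, \eqref{local} follows.
\end{proof}

\subsection{Positivity at all energies}
From now on $n$ is a prime with $n\equiv-1\pmod q$. Since $\alpha=p/q$,
\begin{equation}\label{anp}
\alpha_n=\frac{n+1}{q}\cdot\frac pn .
\end{equation}
Thus $k\cdot\alpha_n\in\Z$ if and only if $n\mid k\cdot p$. For large $n$ the
frequency $\alpha_n$ has order $n$ and is again good.

\begin{proposition}\label{start}
For all large such $n$, we have $L(V,E,\alpha_n)>0$ for every $V\in\cK$ and every
$E\in\R$.
\end{proposition}

\begin{proof}
Otherwise $L(V_n,E_n,\alpha_n)=0$ for infinitely many $n$. The $E_n$ are bounded,
so we may assume that $(V_n,E_n)\to(V,E)$. By Proposition~\ref{lsc},
$L(V,E,\alpha)=0$, that is $|\Delta|\le2$ on $\T^d$. At a regular $\theta$ we then
have $|\Delta(\theta+tp)|<2$ for all real $t$, since a real zero of $\Delta^2-4$
would be multiple. So $S$ is not constant, by Lemma~\ref{nonconst}(i). But
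Lemma~\ref{sqfree2} applies to the good frequencies $\alpha_n$, and hence $S$ is
constant by Lemma~\ref{const}.
\end{proof}

\section{Theorem~\ref{thm2} with $\alpha$ non-resonant}

We use the following theorem of Bourgain \cite{Bou2}, in the form given by Powell
\cite{Pow}.

\begin{lemma}\label{cont}
The exponent $L(V,E,\alpha)$ is jointly continuous in the analytic potential $V$,
the energy $E$ and the frequency $\alpha$, at every point at which $\alpha$ is
non-resonant.
\end{lemma}

The lemma does not apply at the rational frequencies of Proposition~\ref{start}.
We get from these to a non-resonant frequency by using Proposition~\ref{lsc}
infinitely often.

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $T=3+\max_{\cK}\|V\|_\infty$. For $|E|\ge T$ we have $L\ge\log2$ at every
frequency. Put
\[
c(\alpha)=\inf\{L(V,E,\alpha):V\in\cK,\ |E|\le T\}.
\]
By Proposition~\ref{start} and the continuity of \eqref{Lrat}, any non-empty open
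set $O\subset\T^d$ contains a good $\alpha^{(1)}$ with $c(\alpha^{(1)})>0$. Fix
$0<c_0<c(\alpha^{(1)})$ and a closed ball $\mathcal B_1\subset O$ centred at
$\alpha^{(1)}$.

Suppose that we have a good $\alpha^{(j)}$ with $c(\alpha^{(j)})>c_0$, and a closed
ball $\mathcal B_j$ centred there. Choose $p$ adapted to $\alpha^{(j)}$ with
$k\cdot p\ne0$ for $0<|k|\le j$, and form the frequencies \eqref{anp}. By
Proposition~\ref{lsc} and compactness, $\liminf c(\alpha_n)\ge c(\alpha^{(j)})$. So
for large $n$ the frequency $\alpha^{(j+1)}=\alpha_n$ is good, lies in the interior
of $\mathcal B_j$, and satisfies
\[
c(\alpha^{(j+1)})>c_0,\qquad k\cdot\alpha^{(j+1)}\notin\Z\quad(0<|k|\le j).
\]
Let $\mathcal B_{j+1}\subset\mathcal B_j$ be a closed ball centred at
$\alpha^{(j+1)}$, of radius less than $1/j$, on which the last condition persists.

The balls shrink to a non-resonant point $\alpha^*\in O$. By \eqref{L} the exponent
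is an infimum of continuous functions of $\alpha$, so
\[
L(V,E,\alpha^*)\ge\limsup_{j\to\infty}L(V,E,\alpha^{(j)})\ge c_0
\qquad(V\in\cK,\ |E|\le T).
\]
By Lemma~\ref{cont} and compactness, $c(\alpha)\ge c_0/2$ on a neighbourhood of
$\alpha^*$. Thus $\bigcap_{V\in\cK}\Omega(V)$ has an interior point in $O$. As
noted in \S3.1, this proves the theorem.
\end{proof}

\section{Theorem~\ref{thm3}}

\subsection{Localization}
We quote the localization theorem of Bourgain and Goldstein \cite{BG}; see
\cite[Chapter 10]{Bou3} for general $d$.

\begin{lemma}\label{BGlem}
Let $V$ be real analytic on $\T^d$ and fix $\theta$. Suppose that
$L(V,E,\alpha)\ge c>0$ for all $E\in\R$ and all $\alpha$ in a box $\mathcal B$.
Then for almost every $\alpha\in\mathcal B$ the operator $H_{\alpha,\theta}$ has
pure point spectrum with exponentially decaying eigenfunctions.
\end{lemma}

It is usually stated with $\mathcal B=\T^d$, but its proof uses the lower bound
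only at the frequencies under consideration. The set $\Omega(V)$ is a countable
union of such boxes, and Theorem~\ref{thm3}(i) follows.

\subsection{The dual operator}
For (ii) we follow an argument of Delyon \cite{Del}. Suppose that
$\widehat H_{\alpha,x}\psi=E\psi$ with $0\ne\psi\in\ell^2(\Z^d)$, and put
$\Psi(\theta)=\sum\psi(k)e(k\cdot\theta)\in L^2(\T^d)$. By \eqref{dual}, for almost
every $\theta$ the sequence $u_n=e(nx)\Psi(\theta+n\alpha)$ solves
$H_{\alpha,\theta}u=Eu$. We have
\[
|u_n|^2+|u_{n-1}|^2=G(\theta+n\alpha),\qquad
G(\theta)=|\Psi(\theta)|^2+|\Psi(\theta-\alpha)|^2 .
\]
The rotation by $\alpha$ is ergodic and $L(V,E,\alpha)>0$. So by Oseledets'
theorem, $G(\theta+n\alpha)$ tends to $0$ or to $\infty$ as $n\to+\infty$, for
almost every $\theta$. This contradicts Poincar\'e recurrence to a set
$\{C^{-1}<G<C\}$ of positive measure, and Theorem~\ref{thm3} is proved. \qed

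\section{Appendix: slowly varying products}

We keep the notation of \S2.1, so that $B_n\to B$ locally uniformly on $\C^d$. For
$J=[t_0,t_1]$ let $\Pi_n(J,\theta)$ be the product of the matrices
$B_n(\theta+jp/n)$ with $t_0\le j/n<t_1$, later factors standing on the left.

\begin{lemma}\label{slow}
\emph{(i)} Uniformly for $\theta$ in a compact subset of $\C^d$,
\[
\frac1n\log\|\Pi_n(J,\theta)\|\le|J|\max_{t\in J}\ell(\theta+tp)+o(1).
\]
\emph{(ii)} For real $\theta$, and uniformly in $\varphi\in\R$,
\[
\widetilde\Pi_n(J,\theta)(\varphi)-\varphi=nS_J(\theta)+o(n).
\]
\end{lemma}

\begin{proof}
Fix $N$, and group the factors into blocks of length $N$, with fewer than $N$ left
over. As $n\to\infty$, the block beginning at $j/n=t$ is $B(\theta+tp)^N+o(1)$
uniformly, and the same is true of the lifts. Putting $B$ in triangular form by a
unitary matrix shows that $\|B^N\|\le(1+N\|B\|)e^{N\ell}$. By \eqref{rot}, the lift
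of $B^N$ moves every $\varphi$ by $N\rho$, with an error of at most $\pi$. Now sum
over the blocks, and let $n\to\infty$ and then $N\to\infty$.
\end{proof}

\begin{lemma}\label{barrier}
Let $\theta$ be real with $|\Delta(\theta+tp)|>2$ on $J$, and let $\eta>0$. There
are matrices $R,R'\in SL_2(\R)$, independent of $\sigma$ and bounded in $n$, such
that for all $\sigma$ in a complex neighbourhood of $0$ and all large $n$,
\[
\Pi_n(J,\theta+\sigma\mathbf e_1)
=R'\left\{\kappa\binom1\xi(1,\ \xi')+\kappa^{-1}\diag(0,1)\right\}R^{-1}.
\]
Here $\kappa,\xi,\xi'$ are holomorphic in $\sigma$ and real for real $\sigma$, and
\[
|\xi|,|\xi'|\le\frac12,\qquad
\frac1n\log|\kappa|\ge\int_J\ell(\theta+tp)\,dt-\eta .
\]
If $J=[0,1]$, one can take $R'=\pm R$.
\end{lemma}

\begin{proof}
For $t$ near $J$ let $R(t)\in SL_2(\R)$ be continuous, with columns of equal length
which are an expanding and a contracting eigenvector of $B(\theta+tp)$. This
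determines $R(t)$ up to sign. Let $\mu(t)$ be the expanding eigenvalue, and let
$\varepsilon>0$ be small. For $\sigma$ near $0$, $n$ large and $t=j/n$,
\[
R(t+1/n)^{-1}B_n(\theta+\sigma\mathbf e_1+tp)R(t)
=\diag(\mu(t),\mu(t)^{-1})+O(\varepsilon).
\]
Such a matrix and its transpose preserve the cone $|z_2|\le\frac12|z_1|$ in $\C^2$,
and on it they multiply $z_1$ by $\mu(t)+O(\varepsilon)$. So the first column
$(\kappa,\kappa\xi)$ and the first row $(\kappa,\kappa\xi')$ of their product lie
in the cone, and $\kappa$ satisfies the stated bound. The fourth entry is
$\kappa\xi\xi'+\kappa^{-1}$, because the determinant is $1$.
\end{proof}

\begin{lemma}\label{harnack}
There is an absolute constant $C_0$ with the following property. If $g$ is
holomorphic with $|g|\le1$ on $|\sigma|<4\delta$, and $\sigma_0\in[-\delta,\delta]$,
then
\[
\frac1{2\delta}\int_{-\delta}^{\delta}\log\frac1{|g(\sigma)|}\,d\sigma
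\le C_0\log\frac1{|g(\sigma_0)|}.
\]
\end{lemma}

\begin{proof}
Write $g$ as a Blaschke product times a zero-free function bounded by $1$. It is
enough to treat each factor. For a factor without zeros in $|\sigma|<2\delta$ the
claim is Harnack's inequality. For a Blaschke factor with its zero in that disc,
the left-hand side is bounded above, and $\log(1/|g(\sigma_0)|)$ is bounded below,
by positive absolute constants.
\end{proof}

\end{document}
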